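# Proof of Bose–Einstein condensation up to the critical temperature in a lattice mixture of Bose and Fermi particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** A three-dimensional lattice mixture of bosons and mobile spin-1/2 fermions with point interactions is studied without the self-consistent field approximation. The attraction between fermions may have any strength. The boson-boson and boson-fermion interactions are weak, but independent of the volume. It is proved that in the thermodynamic limit the exact Gibbs state contains a condensate at every temperature below the condensation temperature of the ideal gas with the same boson density, and that above this temperature the boson correlations decay exponentially. Hence a Fermi admixture lowers the transition temperature at fixed total density. The chemical and thermodynamic potentials of the condensed phase are found to first order in the boson couplings. The proof rests on an exact worldline representation in which the weights are positive and the fermions act on the bosons locally.

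## I. Introduction

Condensation is an exact property of the ideal Bose gas [1]. For interacting particles Penrose and Onsager [2] identified it with a macroscopic eigenvalue of the one-particle density matrix. For a long time the main short-range systems in which this could be established in the thermodynamic limit were hard-core lattice gases at half filling [3]. Recent preprints of OpenAI [4] prove condensation in the dilute one-component gas at sufficiently low temperature, without locating the transition. Upper bounds on the transition temperature of that gas are given in [5].

Mixtures of bosons with attractive two-component fermions have been realized in atomic gases [6], and in an optical lattice they are described by the Bose-Fermi-Hubbard model [7]. Poluektov and Soroka [8] treated such a mixture with delta-like interactions in the self-consistent field approximation. They found that the admixture lowers the condensation temperature, which is fixed by the boson density alone, and that the thermodynamic potential of the condensed phase contains the inverse boson coupling. Stability and shifts of the transition were studied by mean-field and perturbative methods in [9]. Rigorous work on mixtures concerns effective dynamics and low-energy spectra in scaling limits [10]. We know of no proof of condensation in the thermodynamic limit for a mixture with mobile fermions and short-range interactions. The obstacle is that the fermions produce a nonlocal, retarded interaction between the bosons, while the method of [4] starts from a pointwise nonnegative Gibbs kernel.

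In this paper we prove condensation in the exact Gibbs state of the lattice mixture and locate the transition at weak coupling. First an operator identity replaces the fermions by point vertices with positive weights. Then the normal phase and the thermodynamics of the condensed phase are treated. Next we show that, apart from a sparse set of cells, every part of the system contains many long worldlines that decouple from each other. Finally these worldlines are shown to carry long-range order.

The last step follows a known strategy. Averaging over unpredictable paths comes from [11,12], and the reassignment of points along a path from Peres and Sly [13]. Its application to condensation, with detours around bad cells and comparison through a common measure, is due to [4]. No result of [4] is assumed here. Squared fermion traces and expansions in shifted densities are familiar from Monte Carlo methods [14], and our random bonds are of Edwards–Sokal type [15].

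## II. Hamiltonian of the fermion-boson system and the main result

Let $\Lambda=(\mathbb Z/L\mathbb Z)^3$, and let $a_x$ and $c_{x\sigma}$ be the boson and fermion operators. Put $n_x=a_x^\dagger a_x$, $m_{x\sigma}=c_{x\sigma}^\dagger c_{x\sigma}$, $m_x=m_{x\uparrow}+m_{x\downarrow}$, and $a(f)=\sum_xf(x)a_x$ for real $f$. Let $h$ be minus the lattice Laplacian and $p_t(x)$ the kernel of $e^{-th}$. The Hamiltonian is $H=H_B+H_F+H_{FB}$, where

$$
\begin{aligned}
H_B&=\sum_{x,y}h_{xy}a_x^\dagger a_y+\sum_x\Big[\frac\lambda2n_x(n_x-1)-\mu n_x\Big],\\
H_F&=-t_F\sum_{x\sim y,\,\sigma}c_{x\sigma}^\dagger c_{y\sigma}-\sum_x\big[\mu_Fm_x+Um_{x\uparrow}m_{x\downarrow}\big],\qquad
H_{FB}=g\sum_xn_xm_x .
\end{aligned}\tag{1}
$$

This is the Hamiltonian of [8] on a lattice, with $g_B=\lambda$, $g_{FB}=g$, $g_F=-U$. We write $Z=\mathrm{Tr}\,e^{-\beta H}$, $\Omega=-T\ln Z$, $T=1/\beta$, and fix $\mu$ by the condition $\langle n_x\rangle=\rho$.

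Let $\mathcal P_F(\mu_F)$ be the pressure of the pure Fermi gas. It is convex, and so differentiable at all but countably many $\mu_F$. Let $\mathcal P_B$ be the pressure of the ideal Bose gas at $\mu=0$. The critical density of that gas is

$$
\rho_c=\sum_{j\ge1}p_{j\beta}(0)=\int_{[-\pi,\pi]^3}\frac{d^3k}{(2\pi)^3}\,\frac1{e^{2\beta\sum_i(1-\cos k_i)}-1},\tag{2}
$$

with the kernel taken on $\mathbb Z^3$. Put $\rho_0=\rho-\rho_c$. Below, $|x|$ is the maximum norm, and $C,c$ are positive constants that depend only on the fixed parameters. The symbol $o(1)$ refers to $L\to\infty$ followed by $\lambda\to0$, uniformly in $g$.

**Theorem.** *Fix $\beta,U,\rho,\Gamma>0$, a real $t_F$, and a value $\mu_F$ at which $\rho_F=\mathcal P_F'(\mu_F)$ exists. There is $\lambda_0>0$ such that for $0<\lambda<\lambda_0$, $|g|\le\Gamma\lambda$ and all $L\ge L_0(\lambda)$ we have $\langle m_x\rangle=\rho_F+o(1)$, and the following holds.*

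*(a) If $\rho<\rho_c$, then $0\le\langle a_y^\dagger a_x\rangle\le Ce^{-c|x-y|}$.*

*(b) If $\rho>\rho_c$, there is a condensate:*

$$
c\ \le\ n_{\rm BEC}\equiv L^{-6}\sum_{x,y}\langle a_y^\dagger a_x\rangle\ \le\ \rho_0+o(1).\tag{3}
$$

*(c) If $\rho>\rho_c$, then*

$$
\mu=\lambda(\rho+\rho_c)+g\rho_F+o(\lambda),\qquad
-\frac{\Omega}{L^3}=\mathcal P_B+\mathcal P_F+\frac\lambda2(\rho^2+\rho_c^2)+o(\lambda).\tag{4}
$$

Let $T_0(\rho)$ be the temperature at which $\rho_c=\rho$. It increases strictly with $\rho$. At total density $n$ and fermion concentration $x$, the theorem places the weak-coupling transition at $T_0(n(1-x))$, which tends to $T_0(n)(1-x)^{2/3}$ at low density. If $T_0(n(1-x))<T<T_0(n)$, the weakly interacting Bose gas of density $n$ is condensed (take $g=0$), while the mixture is normal.

We use standard random walk estimates [16] freely. The volume is always so large that the torus kernel can be replaced by the kernel on $\mathbb Z^3$ for times of order $1/\lambda$.

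## III. Worldline representation with positive weights

The bosons are described by the Feynman–Kac formula [17]. A *leg* is a path of the walk with generator $-h$ on the time interval $[0,\beta]$. A configuration consists of $N_B$ legs and a permutation that gives each leg a successor, starting where that leg ends. The free measure is the product of the walk measures, divided by $N_B!$. The point where a leg meets its successor is a *junction*. The legs form *loops*, and $n_x(t)$ is the number of legs at $x$ at time $t$. The quantity $Z\langle a_y^\dagger a_x\rangle$ has the same representation with one *broken* junction, at which a leg ends at $x$ and its successor starts at $y$.

The fermions contribute the nonlocal factor

$$
D_F=\mathrm{Tr}\,\mathcal T\exp\Big(-\int_0^\beta\big[H_F+g\textstyle\sum_xn_x(t)m_x\big]dt\Big),
$$

where $\mathcal T$ denotes time ordering. To localize it, put $\kappa=|g|/U\le1/2$, $\eta=\operatorname{sign}g$, and $Q_{x,k}=(m_{x\uparrow}-\eta k)(m_{x\downarrow}-\eta k)$. Let $E_k$ be the average over a binomial variable $k$ with parameters $n_x$ and $\kappa$. Since $E_kk=\kappa n_x$ and $E_kk^2=\kappa^2n_x(n_x-1)+\kappa n_x$,

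$$
-Um_{x\uparrow}m_{x\downarrow}+gn_xm_x=-U\,E_kQ_{x,k}+\frac{g^2}Un_x(n_x-1)+|g|n_x .\tag{5}
$$

Expand $D_F$ in powers of the first term on the right. Each term of the series is a set of space-time points $v$, the *vertices*. At a vertex we *tag* a subset of $k_v$ of the $n_v$ legs present there. With $\tilde\lambda=\lambda+2g^2/U$, the weight of a configuration becomes

$$
\exp\Big[\beta(\mu-|g|)N_B-\frac{\tilde\lambda}2\int_0^\beta\sum_xn_x(n_x-1)\,dt\Big]\prod_v\big[U\kappa^{k_v}(1-\kappa)^{n_v-k_v}\big]\;\mathcal D^2 .\tag{6}
$$

Here $\mathcal D$ is the trace, for free fermions of one spin direction, of the time-ordered product of the operators $m_{x_v\uparrow}-\eta k_v$. It is real and the same for both spins. So (6) is nonnegative, and in particular $D_F\ge0$.

The number $\mathcal D$ depends only on the vertices and on the $k_v$. An untagged worldline therefore feels the fermions only through a factor $1-\kappa$ at each vertex it passes. We write $\mathbb P,\mathbb E$ for the probability measure defined by (6).

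We shall also need the perturbed Hamiltonians

$$
H'=H+\sum_x(\varphi_xn_x-\psi_xn_x^2),\qquad0\le\varphi_x\le\lambda,\quad0\le\psi_x\le\lambda/4,\tag{7}
$$

with the same $\mu$. Primes refer to them.

A *segment* is a string of $j$ consecutive legs on a loop with more than $j$ legs. Segments are *disjoint* if they share no junction, end points included. For a segment $\omega$ from $x$ to $y$, let $D(\omega)$ be the diameter of its range, and

$$
n_*(\omega)=\sqrt{n_x(0)n_y(0)},\qquad I(\omega)=\lambda\int_\omega\big(n_{\omega(t)}(t)-1\big)dt .
$$

Put $\zeta=\mu+2|g|+\lambda/4$. Let $E_x$ be the expectation for the free walk from $x$. Let $\nu$ be the loop measure in which closed walks of duration $j\beta$, with arbitrary starting site, have the weight $e^{\zeta\beta j}/j$.

**Lemma 1.** *For $F\ge0$, summing over ordered $k$-tuples of disjoint segments with $j$ legs, or of distinct loops, respectively,*

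$$
\mathbb E'\sum\prod_{i=1}^k\frac{F(\omega_i)\,e^{I(\omega_i)/4}}{n_*(\omega_i)}\le\Big(e^{\zeta\beta j}\sum_xE_xF\Big)^k,\qquad
\mathbb E'\sum\prod_{i=1}^kF(\omega_i)\le\Big(\int F\,d\nu\Big)^k.\tag{8}
$$

*Moreover,*

$$
0\le\langle a_y^\dagger a_x\rangle\le\sum_{j\ge1}e^{\zeta\beta j}p_{j\beta}(x-y).\tag{9}
$$

*Proof.* Sum over the vertices, so that the fermions enter through $D_F\ge0$, and take the segments out of the configuration. The on-site boson energy is $(\lambda/2-\psi_x)n(n-1)+(\varphi_x-\psi_x-\mu)n$. Removing $i$ of $n$ bosons lowers the first term by at least $\lambda i(n-1)/4$. This compensates the factors $e^{I/4}$, and the removed legs leave a factor at most $e^{(\mu+\lambda/4)\beta jk}$.

The remainder has $k$ broken junctions, and its occupation numbers do not exceed the original ones. Its total weight, including the factors $1/n_*$, is therefore at most

$$
\mathrm{Tr}\Big[\mathcal Te^{-\int_0^\beta(H'+W(t))dt}\prod_in_{y_i}^{-1/2}\prod_ia_{y_i}^\dagger\prod_ia_{x_i}\prod_in_{x_i}^{-1/2}\Big].
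$$

Here $W(t)$ is the sum of $gm_x$ over the positions of the removed legs. It is piecewise constant, and $\|W\|\le2|g|jk$. The product of boson operators has norm at most one. Hölder's inequality for traces bounds the expression by $Z'e^{2|g|\beta jk}$, which gives the first inequality. The other two follow in the same way, by removing whole loops or the whole open worldline. No boson operators are then left in the trace. ∎

## IV. The mixture in the absence of condensate

Let $\rho<\rho_c$, and choose $\mu_1<0$ at which the ideal Bose gas has density greater than $\rho$. At any fixed negative chemical potential, the pressure of the mixture tends to the ideal Bose pressure plus $\mathcal P_F$. The upper bound follows from $\lambda\ge0$ and $gn_xm_x\ge-2|g|n_x$. The lower bound follows from the Gibbs variational principle with the decoupled state.

By convexity, the boson density at $\mu_1$ tends to its ideal value. The density increases with the chemical potential, so $\mu<\mu_1$. Then $\zeta<\mu_1/2$ for small $\lambda$, and (9) proves part (a).

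## V. Thermodynamics of the mixture below the transition

From now on $\rho>\rho_c$. In any Gibbs state, $\ln t\ge1-1/t$ applied in the energy basis gives the known inequality [18]

$$
\beta\langle A^\dagger[H,A]\rangle\ge\langle[A^\dagger,A]\rangle .\tag{10}
$$

Adding the cases $A=a(f)$ and $A=a^\dagger(f)$, we obtain for $\psi=0$

$$
(f,hf)+\sum_xf(x)^2\big(2\lambda\langle n_x\rangle'+g\langle m_x\rangle'+\varphi_x-\mu\big)\ge0 .\tag{11}
$$

Constant $f$ and $\varphi=0$ give $\mu\le2\lambda\rho+2|g|$. If $\zeta\le-\lambda$, then (9) would give $\rho<\rho_c$ for large $L$. Hence $|\mu|,|\zeta|\le C\lambda$. Put $\xi=\lambda^{-1/2}$.

**Lemma 2.** *If $0<w(x)\le w(y)e^{|x-y|/\xi}$ for all $x,y$, then $\sum_xw(x)\langle n_x^2\rangle'\le C\sum_xw(x)$.*

*Proof.* Let $j=\lceil1/\lambda\rceil$. Write $n=n^s+n^l$, where $n^s$ comes from loops with at most $j$ legs. By (8), with $\rho_j=\sum_{i\le j}e^{\zeta\beta i}p_{i\beta}(0)\le C$, we have $\mathbb E'(n_x^s)^2\le2\rho_j^2+\rho_j\le C$.

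Every leg of a longer loop lies in exactly $j$ segments of $j$ legs. Let $w_*$ be the geometric mean of $w$ at the ends of a segment. Then

$$
\int_0^\beta\sum_xw\,n_x^l(n_x-1)\,dt\le\sum_\omega w_*e^{D/\xi}I\le\frac\beta4\sum_\omega w_*n_*+C\sum_\omega\frac{w_*e^{2D/\xi}e^{I/4}}{n_*},
$$

where we used the arithmetic-geometric mean inequality and $I^2\le Ce^{I/4}$. We have $\sum_\omega w_*n_*\le\sum_xw\,n_x(0)^2$. By (8) and $E_xe^{3D/\xi}\le C$, the last term has expectation at most $C\sum w$. It remains to use $n^2\le n^l(n-1)+n^2/4+(1+n^s)^2$. ∎

**Lemma 3.** *For every $\delta>0$ there are $b$ and $C_\delta$ such that, for each cube $\Delta$ of side $b$, with $m_\Delta$ and $n_\Delta$ the particle numbers in it,*

$$
\big\langle|m_\Delta-\rho_Fb^3|\big\rangle'\le\delta b^3+C_\delta\lambda\langle n_\Delta\rangle'.\tag{12}
$$

*Proof.* Ordering the fermion modes of $\Delta$ first, we regard them as a tensor factor. They are coupled to the rest by terms whose expectation is at most $Cb^2+2|g|\langle n_\Delta\rangle$ in modulus. As a trial state, take the product of the Gibbs state $\gamma_\Delta$ of the isolated Fermi cube and the true reduced state of the rest. The variational principle and subadditivity of entropy show that the true state of the cube has relative entropy $S\le Cb^2+4\beta|g|\langle n_\Delta\rangle'$ with respect to $\gamma_\Delta$. For $\tau>0$ the entropy inequality gives

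$$
\tau\langle|m_\Delta-\rho_Fb^3|\rangle'\le S+\ln\sum_\pm\mathrm{Tr}\,\gamma_\Delta e^{\pm\tau(m_\Delta-\rho_Fb^3)}.
$$

As $b\to\infty$, the logarithm divided by $b^3$ has a limit that is $o(\tau)$, because $\mathcal P_F$ is differentiable. Choose $\tau$ small and then $b$ large. ∎

This proof does not use $\rho>\rho_c$, so $\langle m_x\rangle=\rho_F+o(1)$ in both phases.

Let us derive (4). Lemma 2 gives $\langle n_x^2\rangle\le C$. Take $A=a_x^3$ in (10). We have

$$
[H,a_x^3]=-3a_x^2\,a(h\delta_x)-3\big(\lambda(n_x+1)+gm_x-\mu\big)a_x^3 .
$$

For a neighbor $y$, the Schwarz inequality and translation invariance give

$$
|\langle a_x^{\dagger3}a_x^2a_y\rangle|\le\langle n_x^3\rangle\le\langle a_x^{\dagger3}a_x^3\rangle+3\langle n_x^2\rangle .
$$

So the hopping contributes at most $C$ to the left side of (10). It follows that $\lambda\langle n_x^4\rangle\le C+C\lambda\langle n_x^3\rangle$. Therefore $\langle n_x^4\rangle\le C/\lambda$ and $\langle n_x^3\rangle\le C\lambda^{-1/2}$.

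Let $Y$ be a product of at most three operators $a(f)$ or $a^\dagger(f)$ with $\|f\|_1\le1$, possibly multiplied by $m_z$. For $\|u\|_1\le1$, differentiate

$$
Z^{-1}\mathrm{Tr}\big[e^{-(\beta-\tau)H}a(e^{(\tau-\beta)h}u)\,e^{-\tau H}Y\big]
$$

with respect to $\tau$. The hopping cancels, and only the operators $W_x=(\lambda n_x+gm_x-\mu)a_x$ remain. By the Schwarz inequality in the energy basis, the derivative is bounded by

$$
\langle W_x^\dagger W_x+W_xW_x^\dagger\rangle^{1/2}\langle Y^\dagger Y+YY^\dagger\rangle^{1/2}\le C\lambda(1+\langle n_x^3\rangle).
$$

Thus $\langle Ya(u)\rangle=\langle a(e^{-\beta h}u)Y\rangle+O(\lambda^{1/2})$. Iterate this $j_0=\lfloor\lambda^{-1/4}\rfloor$ times, and put $b_z=a(e^{-j_0\beta h}\delta_z)$:

$$
\langle Ya_z\rangle=\sum_{j=1}^{j_0}\big\langle[a(e^{-j\beta h}\delta_z),Y]\big\rangle+\langle Yb_z\rangle+o(1).\tag{13}
$$

In this sum a commutator with $a_z^\dagger$ yields $\rho_c+o(1)$, and a commutator with $b_z^\dagger$ yields $o(1)$. Repeated use of (13) and its complex conjugate gives

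$$
\begin{aligned}
\langle b_z^\dagger b_z\rangle&=\rho_0+o(1),\\
\langle a_z^{\dagger2}a_z^2\rangle&=2\rho_c(\rho+\rho_0)+\langle b_z^{\dagger2}b_z^2\rangle+o(1),\\
\langle n_zm_z\rangle&=\rho_c\rho_F+\langle m_zb_z^\dagger b_z\rangle+o(1).
\end{aligned}\tag{14}
$$

Since $n_{\rm BEC}\le\langle b_z^\dagger b_z\rangle$, the first line proves the upper bound in (3). Since $[b_z,b_z^\dagger]\to0$, we have $\langle b_z^{\dagger2}b_z^2\rangle\ge\rho_0^2-o(1)$.

In the third line, $b_z$ may be replaced by $b_0$ for $z$ in a fixed cube, because $\|p_{j_0\beta}(\cdot-z)-p_{j_0\beta}\|_1\to0$. Average over the cube, and use (12) and $\langle(b_0^\dagger b_0)^2\rangle\le C$. This gives $\langle n_zm_z\rangle=\rho\rho_F+o(1)$. So the $\lambda$ and $g$ terms of (1) contribute at least $e(\rho)-o(\lambda)$ per site, where

$$
e(\rho)=\lambda\big[\rho^2-\tfrac12(\rho-\rho_c)^2\big]+g\rho\rho_F .
$$

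Comparison with the ideal Bose gas at chemical potential $-\lambda^2$ and the pure Fermi gas now yields

$$
\Omega/L^3\ge-\mathcal P_B-\mathcal P_F+e(\rho)-\mu\rho-o(\lambda).
$$

Conversely, take the product of these two Gibbs states and shift $a_x$ by the constant $(\rho'-\rho_c)^{1/2}$. The shift changes neither the kinetic energy nor the entropy. For every fixed $\rho'\ge\rho_c$, Wick's theorem gives

$$
\Omega/L^3\le-\mathcal P_B-\mathcal P_F+e(\rho')-\mu\rho'+o(\lambda).
$$

Taking $\rho'$ close to $\rho$ on either side shows that $\mu=e'(\rho)+o(\lambda)$. Taking $\rho'=\rho$ gives $\Omega$. This proves part (c).

## VI. Local stability of the uniform state

Call a random set $\mathcal B$ of cells *$\varepsilon$-sparse* if $\mathbb P(A\subset\mathcal B)\le\varepsilon^{|A|}$ for every set $A$ of cells. A union of $k$ such sets is $k\varepsilon^{1/k}$-sparse. At the cost of replacing $\varepsilon$ by $\varepsilon^c$, it suffices to consider *separated* sets $A$, whose cells are a large fixed number of cell sides apart.

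Put $\delta=\min(1,\rho_0/10)$ and $R=(30/\delta)^{1/2}$, and let $\ell\in[R\xi,2R\xi]$ be an integer. Tile a cube in $\Lambda$, of side between $L/4$ and $L/2$, by *large cells* of side $\ell$. For such a cell $\Delta$, let $\Delta^+$ be its $10\ell$-neighborhood. Let $v_x$ be the number of vertices at $x$, and $K=\lfloor\varepsilon_1\ell^2\rfloor$.

A junction is *proper* if its loop has more than $4K$ legs, and the $4K$ legs centered at it are untagged and have diameter at most $\ell$. The cell $\Delta$ is *regular* if:

- (R1) $\int_0^\beta\sum_{x\in\Delta^+}n_x^2\,dt\le M\ell^3$;
- (R2) $\sum_{x\in\Delta^+}v_x/(1+|x-z|)\le M\ell^2$ for all $z\in\Delta^+$;
- (R3) at least $\delta\ell^3/20$ proper junctions lie within distance $\ell$ of $\Delta$.

**Lemma 4.** *The constants $M$ and $\varepsilon_1\le1/2$ can be chosen so that the irregular cells form an $o(1)$-sparse set.*

*Proof.* Let $A$ be separated, $X=\bigcup_{\Delta\in A}\Delta^+$, and $w(x)=e^{-\mathrm{dist}(x,X)/\ell}$. The variational principle gives $\ln(Z'/Z)\le\beta\langle H-H'\rangle'$. With Lemma 2 this implies

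$$
\mathbb E\exp\Big(\frac{\tau\lambda}4\int_0^\beta\sum_xw\,n_x^2\,dt\Big)\le e^{C\tau\lambda\ell^3|A|},\qquad0\le\tau\le1 .\tag{15}
$$

Since $\lambda\ell^3\asymp\ell$, the cells that violate (R1) are $e^{-c\ell}$-sparse for large $M$.

*Vertices.* Multiplying the weight of every vertex by $1+\phi_x(k,n)$, with bounded $\phi\ge0$, amounts to subtracting $U\sum_xE_k[\phi_xQ_{x,k}]$ from $H$. Since $Q_{x,k}\le(1+k)^2$, monotonicity of $\mathrm{Tr}\,e^{-\beta H}$ gives

$$
\mathbb E\prod_v\big(1+\phi_{x_v}(k_v,n_v)\big)\le\mathbb E\exp\int_0^\beta\sum_xU\,E_k\big[\phi_x(k,n_x)(1+k)^2\big]dt .\tag{16}
$$

We combine this with (15) for three choices of $\phi$, supported in $X$.

1. Take $\phi=e^{s_x}-1$, where $s_x=1/(1+|x-z_\Delta|)$ on $\Delta^+$. The summand in (16) is at most $Cs_x(1+\lambda^2n_x^2)$, so the right side is at most $e^{C\ell^2|A|}$. There are at most $(C\ell^3)^{|A|}$ choices of the points $z_\Delta$. Hence violations of (R2) are $e^{-c\ell^2}$-sparse for large $M$.
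2. Take $\phi=(e^k-1)\mathbf 1\{n\le1/\lambda\}$. The summand is at most $C\lambda n_x\le C\lambda+\lambda n_x^2/4$, so the right side is at most $e^{C\lambda\ell^3|A|}$.
3. Take $\phi=\lambda^{-1/2}\mathbf 1\{n>1/\lambda\}$. The summand is at most $C\lambda^{3/2}n_x^2$, so the right side is at most $C^{|A|}$.

By the last two choices, outside an $o(1)$-sparse set of cells, $\Delta^+$ contains at most $M\lambda\ell^3$ tags.

*Absence of holes.* Let $f_\Delta$ be the product of sines, bounded by one, that vanishes just outside $\Delta$. Then $(f_\Delta,hf_\Delta)\le\delta\lambda\|f_\Delta\|^2$. Put $\chi=\sum_{\Delta\in A}f_\Delta^2$, so that $\|\chi\|_1\ge\ell^3|A|/8$. Take $\varphi=\delta\lambda\chi$ and $\psi=0$ in (7).

Lemmas 2 and 3 give $\sum\chi\langle m_x\rangle'=(\rho_F+o(1))\|\chi\|_1$. By (4), $\mu\ge2\lambda\rho_c+g\rho_F+9\delta\lambda$. Therefore (11) yields $\sum\chi\langle n_x\rangle'\ge(\rho_c+3\delta)\|\chi\|_1$, and

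$$
\mathbb E\exp\Big(-\delta\lambda\int_0^\beta\sum_x\chi n_x\,dt\Big)=\frac{Z'}Z\le e^{-\beta\delta\lambda(\rho_c+3\delta)\|\chi\|_1}.
$$

So the time average of $\sum\chi n_x$ is at least $(\rho_c+2\delta)\|\chi\|_1$, except with probability $e^{-c\ell|A|}$.

*Proper junctions.* Put $j=4K+1$. For a loop with at most $j$ legs, let $F$ be $\tau/j$ times its contribution to this time average, and let $F=0$ for other loops. Then $F\le\tau$. By dominated convergence in (2), $\int Fd\nu=(\tau/j)(\rho_c+o(1))\|\chi\|_1$. Lemma 1 gives

$$
\mathbb Ee^{\sum F}\le\exp\int(e^F-1)\,d\nu .
$$

With a small fixed $\tau$, we find that short loops contribute at most $(\rho_c+\delta)\|\chi\|_1$, except with probability $e^{-c\ell|A|}$.

Move the origin of time to $t\in[0,\beta)$, which preserves the measure, and consider the segments with $j$ legs that start in a cell of $A$. On average over $t$ there are at least $\delta\ell^3|A|/8$ of them. If such a segment is untagged and $D\le\ell$, it contains $4K$ whole legs of the original configuration, whose central junction is proper. Different segments give different junctions. We now count the exceptions, again on average over $t$.

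Call an end point $y$ heavy if $n_y>M'/w(y)$. At most $2\sum wn_x^2/M'$ segments have a heavy end. By (15), for large $M'$ this is at most $\delta\ell^3|A|/50$, except with probability $e^{-c\ell|A|}$.

Let $Y$ be the number of segments with $D>\ell$ and no heavy end. They have $n_*\le M'e^{D/2\ell}$. By (8), the mean number of disjoint ordered $k$-tuples of them is at most $y_0^k$, where

$$
y_0=CM'\ell^3|A|\,E_0[e^{D/2\ell};D>\ell]\le CM'\sqrt{\varepsilon_1}\,\ell^3|A| .
$$

Each segment meets at most $d=2j+1$ segments, itself included. So the number of tuples is at least $d^kk!\binom{\lfloor Y/d\rfloor}k$. Dividing by $d^kk!$ and summing over $k$ gives $\mathbb E\,2^{Y/d}\le2e^{y_0/d}$. By Jensen's inequality the same holds for the time average of $Y$. For small $\varepsilon_1$ this average is at most $\delta\ell^3|A|/100$, except with probability $2e^{-c\ell|A|}$.

Finally, if the cells of $A$ obey the bound on tags, at most $jM\lambda\ell^3|A|$ segments with $D\le\ell$ are tagged. This is at most $\delta\ell^3|A|/100$ for small $\varepsilon_1$.

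More than $\delta\ell^3|A|/20$ segments remain. Thus, except with probability $5e^{-c\ell|A|}$, the cells of $A$ cannot all obey the bound on tags and violate (R3). ∎

## VII. Decoupled worldlines

For two collections of legs write $(\omega,\omega')=\int_0^\beta\sum_xn_x^\omega n_x^{\omega'}dt$ and $\|\omega\|^2=(\omega,\omega)$. Suppose that untagged paths $\omega_i$ of fixed lengths are varied, while everything else, the *medium*, is held fixed. By (6) their weight relative to the free measure is proportional to

$$
\prod_ie^{-V(\omega_i)}\prod_{i<j}e^{-\tilde\lambda(\omega_i,\omega_j)},\tag{17}
$$

$$
V(\omega)=\tilde\lambda(\omega,\text{medium})+\tfrac12\tilde\lambda\|\omega\|^2+|\ln(1-\kappa)|\cdot\#\{\text{vertices on }\omega\}\ \ge0 .
$$

**Lemma 5.** *Let $\mathcal C$ be a set of paths in $\Delta^+$ from $a$ to $b$, with $j\le\ell^2$ legs and free measure at least $cj^{-3/2}$. If the medium obeys (R1) and (R2), then the mean of $V$ under the free measure conditioned on $\mathcal C$ is at most $C$.*

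*Proof.* Since $p_t\le Ct^{-3/2}$, each half of the conditioned path has bounded density with respect to the free walk started from its end point. Hence the mean of $\|\omega\|^2$ is at most $Cj$. For every $t$, the mean of $n_x^\omega(t)$ is at most

$$
\frac C{1+|x-a|}+\frac C{1+|x-b|}.\tag{18}
$$

By (R1) and the Schwarz inequality, the mean of $(\omega,\text{medium})$ is at most $C\ell^{3/2}\ell^{1/2}$. By (R2), the mean number of vertices on $\omega$ is at most $C\ell^2$. Finally, $\tilde\lambda\ell^2$ and $\kappa\ell^2$ are bounded. ∎

We now introduce a large number $N$ and a small number $\theta$, with $1/\theta$ an integer. They are chosen in this order, before $\lambda$. *The constants $C,c$ do not depend on them.* Put $r=\lceil\theta R\xi\rceil$, $\ell=r/\theta$ and $J=r^2$, and divide each large cell into *small cells* of side $r$.

A path with $J$ legs is *admissible* if $D\le Br$ and $\|\omega\|^2\le Br^2$. Fix $B$ so large that a free bridge between points at distance at most $2r$ is admissible with probability at least $1/2$. This is possible by the bounded density of its halves and Markov's inequality.

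Mark each junction independently with probability $q=N/r^3$. The $J$ legs before and the $J$ legs after a mark are its left and right *arms*, and their outer ends are its *anchors*. A mark is *active* if its loop has more than $2J$ legs, no other mark lies within $2J$ legs of it, and both arms are admissible and untagged.

Two arms of active marks, possibly of the same mark, have interaction energy

$$
0\le u=\tilde\lambda(\omega,\omega')\le u_0\equiv\tilde\lambda Br^2\le C\theta^2 .
$$

It vanishes unless their anchors are within distance $2Br$. For each pair with anchors this close, independently draw a *bond* with probability $1-e^{u-u_0}\le u_0$. If the bond is absent, the factor $e^{-u}$ in (17) is replaced by the constant $e^{-u_0}$. An active mark is *free* if neither of its arms has a bond.

A small cell $s$ is *rich* if two conditions hold. First, its large cell obeys (R1) and (R2) after all arms of active marks are deleted. Second, at least $c_1N$ free marks have both anchors in $s$.

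**Lemma 6.** *There is $c_1>0$ such that, for any $\varepsilon>0$, the small cells that are not rich form an $\varepsilon$-sparse set, if $N$ is large, then $\theta$ is small, and then $\lambda$ is small.*

*Proof.* An $\varepsilon$-sparse set of large cells gives an $\varepsilon^{\theta^3}$-sparse set of small cells. By Lemma 4 we may restrict attention to regular large cells.

*Candidates.* The *window* of a mark consists of the $2K$ legs centered at it. A mark is a *candidate* for $\Delta$ if:

- its loop has more than $2K$ legs, and no other mark lies within $2K$ legs of it;
- its window is untagged and stays in $\Delta^+$;
- both ends of its window are within distance $2\ell$ of $\Delta$.

Fix the unmarked configuration, and in a regular cell select $\lceil\delta\ell^3/20\rceil$ of the proper junctions given by (R3). Put $k_1=\lfloor\delta N\theta^{-3}/40\rfloor$. Fewer than $k_1$ of them are marked with probability at most $e^{-cN\theta^{-3}}$. One of the marked ones has another mark within $2K$ legs with probability at most $C\ell^3Kq^2\to0$. These events are independent for separated cells. So the small cells lying in regular cells with fewer than $k_1$ candidates are $2e^{-cN}$-sparse.

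*Resampling.* Let $A$ be a set of small cells, and $A'$ the set of large cells that meet it. We may assume that $A'$ is separated. If each cell of $A'$ has at least $k_1$ candidates, choose $k_1$ of them at random in each. Condition on everything outside the interiors of the chosen windows.

Replacing a window by another untagged path in $\Delta^+$ with the same ends does not change the set of candidates. So the conditional law of the windows is (17), restricted to such paths. Suppose that the medium obeys (R1) and (R2), as it does when the cells are regular. Let $\varpi_i$ be the normalized law of the $i$-th window with the pair terms omitted. Its normalizing integral is at most $C\ell^{-3}$, because $V\ge0$.

For a small cell $s\subset\Delta$ and points $a',z,b'\in s$, consider the windows that reach $a'$ after $K-J$ legs and continue by admissible arms to $z$ and $b'$. By the lower bound for the heat kernel killed outside $\Delta^+$, the two outer pieces have free measure at least $c\ell^{-3}$ each. The two arms have free measure at least $cr^{-3}$ each. The value of $V$ on the window is at most four times its sum over the pieces. Lemma 5 and Jensen's inequality bound the integral of $e^{-V}$ below by $c\ell^{-6}r^{-6}$.

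Sum over the $r^9$ choices of points. With $\varpi_i$-probability at least $c\theta^3$, the mark becomes active with both anchors in $s$. For different $s$ these events are disjoint.

Summing over $s$, we also see that the normalizing integral is at least $c\ell^{-3}$. So (18) holds for $\varpi_i$, and the mean interaction of two independent windows is at most $C\lambda\ell\to0$. Only windows of the same large cell interact. By Jensen's inequality, for small $\lambda$ the true conditional law is at most $2^{|A'|}\prod_i\varpi_i$.

Under the product law, the number of chosen marks that become active with both anchors in one cell of $A$ is a sum of independent Bernoulli variables. Its mean is at least $ck_1\theta^3|A|\ge2c_1N|A|$, for a suitable $c_1$. By Chernoff's bound, the remaining small cells with fewer than $c_1N$ such active marks are $2e^{-cN}$-sparse.

*Bonds.* Any active mark with an anchor within $2Br$ of $s$ is the start of a leg that stays within $4Br$ of $s$. By (R1) there are at most $Cr^{3/2}\ell^{3/2}$ such legs. So outside an $e^{-cN}$-sparse set, there are at most $CN\theta^{-3/2}$ such marks. Select $\lceil c_1N\rceil$ active marks with both anchors in $s$. They are all free except with probability

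$$
CN\cdot N\theta^{-3/2}\cdot u_0\le CN^2\theta^{1/2},
$$

independently for separated cells. This is small when $\theta$ is small. ∎

## VIII. Long-range order

### A. Reduction to an overlap

Introduce marks and bonds by the same rules in configurations with a broken junction. That junction is marked with probability $q$. All weights are nonnegative. Hence $Z\sum_{x,y}\langle a_y^\dagger a_x\rangle$ is at least $q^{-1}$ times the weight of the configurations in which the broken junction is a free mark.

Let $\mathcal E$ record everything except the arms of the free marks and the pairing of their left arms with their right arms. It includes the anchors. Suppose there are $m$ free marks.

Replace their arms by any admissible untagged paths with the same anchors, still without bonds, and pair them in any way. The distances along loops between neighboring marks, and the arms of all other active marks, are unchanged. So $\mathcal E$ is unchanged. The absent bonds contribute a constant, and therefore the weight factorizes over the arms.

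Let $f_i(x)$ be the integral of $e^{-V}$ over admissible paths from the $i$-th left anchor to $x$. Let $g_i(x)$ be the same integral from $x$ to the $i$-th right anchor. The medium in $V$ consists of the vertices and the legs outside all arms of active marks. For $X\in\Lambda^m$, let $F(X)$ and $G(X)$ be the permanents of the matrices $f_i(X_k)$ and $g_i(X_k)$. Up to one and the same factor depending on $\mathcal E$, the unbroken and broken weights are

$$
\frac1{m!}\sum_XF(X)G(X)\qquad\text{and}\qquad\frac1{(m-1)!}\sum_{X'\in\Lambda^{m-1}}\sum_{x,y}F(X',x)G(X',y).
$$

The normalized function $P=FG/\sum FG$ is the law, given $\mathcal E$, of the positions of the free marks in random order. The Schwarz inequality $\sum_xF\sum_yG\ge(\sum_x\sqrt{FG})^2$ gives

$$
\sum_{x,y}\langle a_y^\dagger a_x\rangle\ge q^{-1}\,\mathbb E\,\mathcal A(P),\qquad\mathcal A(P)=m\sum_{X'}\Big(\sum_x\sqrt{P(X',x)}\Big)^2.\tag{19}
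$$

If $P$ is written as a law of occupation numbers $\Xi$, then

$$
\mathcal A=\sum_{x,y}\sum_\Xi\sqrt{(\Xi_x+1)P(\Xi+\delta_x)\,(\Xi_y+1)P(\Xi+\delta_y)} .
$$

So $\mathcal A$ is concave in $P$, and it does not decrease when deterministic points are added. We may therefore condition on further information, and discard points whose positions are known.

Condition on the pairing $\pi$. The positions become independent, with laws proportional to $f_ig_{\pi(i)}$. Suppose that both anchors of a mark lie in a rich cell $s$. Both factors are at most $Cr^{-3}$ and are supported within $Br$ of $s$. By Lemma 5 they are at least $cr^{-3}$ on $s$ and on its six nearest neighbors.

Thus the law of this position is a mixture in which, for each neighbor $s'$, the uniform law on $s\cup s'$ has a weight $c_2>0$. Draw the component of the mixture, and call $(s,s')$ the type of the mark if this uniform law is drawn.

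Call $s$ *good* if it is rich and has at least $N_1=\lceil c_1c_2N/2\rceil$ marks of each of its types. Otherwise call it *bad*. Rich cells are bad independently, with probability at most $6e^{-cN}$. By Lemma 6 the bad cells are $\varepsilon$-sparse, with $\varepsilon$ as small as we wish.

Keep $N_1$ marks of each type of each good cell, and condition on the positions of all others. The kept marks are uniform within the cells they fall into. From the definition in (19), $\mathcal A$ for them equals $r^3$ times the same functional of the cell occupation numbers $\Xi$. Hence

$$
n_{\rm BEC}\ge\frac{r^6}{NL^6}\sum_{u\ne v}\mathbb E\,\mathcal O(u,v),\qquad\mathcal O(u,v)=\sum_\Xi\sqrt{P_u(\Xi)P_v(\Xi)},\tag{20}
$$

where $u,v$ are small cells and $P_u$ is the law of $\Xi-\delta_u$.

### B. Shifting points along a path

For a type $e=(s,s')$, the number $j_e$ of kept marks that fall into $s'$ is binomial with parameters $N_1$ and $1/2$. These numbers are independent.

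Take a self-avoiding nearest-neighbor path of good cells from $u$ to $v$. For each step, condition one mark of the corresponding type to lie in the earlier cell. Alternatively, condition each of them to lie in the later cell. The resulting laws of the $j_e$ have densities

$$
\prod_e\frac{2(N_1-j_e)}{N_1}\qquad\text{and}\qquad\prod_e\frac{2j_e}{N_1}.
$$

Each factor has mean $1$ and second moment $1+1/N_1$. The law of $\Xi-\delta_u$ in the first case equals the law of $\Xi-\delta_v$ in the second.

Average this common law over a random path $\tilde\gamma$, and call the result $\bar P$. With $\tilde\gamma'$ an independent copy of the path, both $\sum\bar P^2/P_u$ and $\sum\bar P^2/P_v$ are at most

$$
\Theta=E_{\tilde\gamma,\tilde\gamma'}\,e^{|\tilde\gamma\cap\tilde\gamma'|/N_1}.
$$

Two applications of the Schwarz inequality give

$$
\mathcal O(u,v)\ge\Big(\sum\frac{\bar P^2}{\sqrt{P_uP_v}}\Big)^{-1}\ge\frac1\Theta .\tag{21}
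$$

### C. Choice of the paths

Measure distances in small cells. The tiled cube has side $L'\asymp L/r$. Take $u$ in its central cube of side $L'/10$. Take $v$ with $t_1=v_1-u_1\in[L'/20,L'/10]$ and $|v_i-u_i|\le t_1/2$ for $i=2,3$. Such pairs form a fixed positive fraction of all pairs.

For each $k\ge1$, consider the triangular functions of height one and half-width $2^k$, centered at multiples of $2^k$ and supported in $[0,t_1]$. Multiply them by independent vectors, uniform in $[-2^k/8k^2,\,2^k/8k^2]^2$. Let $Y(t)$ be the sum of all these functions. Each component of $Y$ has slope less than $1/2$.

Add $Y$ to the transverse coordinates of the straight line from $u$ to $v$, and take integer parts at integer $t$. This gives points $\gamma(t)$ with steps of length one. Insert at most two cells in each step to obtain a nearest-neighbor path $\gamma$.

Let $t_0<t$ and $d=\min(t-t_0,\,t_1-t)\ge4$. Choose $k$ with $2^{k+1}\le d<2^{k+2}$. One triangle of level $k$ is at least $1/2$ at $t$ and is supported in $(t_0,t_1)$. So, given all coefficients that affect the path up to $t_0$, the probability of any value of $\gamma(t)$ is at most $Ck^44^{-k}\le Cd^{-3/2}$.

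For two independent paths put $S=\sum_{z\in\gamma,\,z'\in\gamma'}e^{-|z-z'|}$. Fix $\gamma'$. Then $S$ is bounded by a sum over $t$ of nonnegative functions of $\gamma(t)$, each of which has bounded sum over the possible values of $\gamma(t)$. Since $\sum d^{-3/2}<\infty$, the conditional mean of the part of this sum from any $t_0$ onward is at most a constant $C_0$. Ordering the times gives $ES^k\le k!\,C_0^k$. Therefore

$$
Ee^{S/2C_0}\le2 .\tag{22}
$$

It remains to avoid the bad cells. A *cluster* is a maximal set of bad cells connected by steps of length at most two. Let $\mathcal G$ be the event that no cluster has more than $L'/100$ cells, and that no cluster $\mathcal K$ lies within distance $2|\mathcal K|$ of $u$ or $v$. At most $C^k$ sets of $k$ cells, connected in this sense, contain a given cell. So $\mathbb P(\mathcal G)\ge1/2$ for small $\varepsilon$ and large $L$.

We use the following theorem of Kesten, in the form of [19, Theorem 4]. Let a finite set in $\mathbb Z^3$ be connected by steps of length one in the maximum norm. Consider the sites at distance one from it that can be joined to infinity by a nearest-neighbor path avoiding it. This exterior boundary is connected by nearest-neighbor steps.

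On $\mathcal G$, follow $\gamma$ until it is about to enter a component of the bad set, in the sense of this theorem. Move along the exterior boundary, which consists of good cells, to the cell that follows the last visit of $\gamma$ to that component. Continue in the same way, and erase loops. The result is a path $\tilde\gamma$ of good cells from $u$ to $v$, and

$$
|\tilde\gamma\cap\tilde\gamma'|\le S+27\sum_{\mathcal K}|\mathcal K|,
$$

where the sum runs over the clusters within distance one of both $\gamma$ and $\gamma'$.

Expand the product over these disjoint clusters and use sparseness. For fixed $\gamma,\gamma'$ and small $\varepsilon$,

$$
\mathbb E\prod_{\mathcal K}e^{|\mathcal K|}\le\exp\Big(\sum_{z\in\gamma,\,z'\in\gamma'}\ \sum_{k\ge\max(1,|z-z'|/2)}(C\varepsilon)^k\Big)\le e^{C\varepsilon S}.
$$

Choose the parameters so that $N_1\ge27$ and $1/N_1+C\varepsilon\le1/2C_0$. Then (22) gives $\mathbb E[\Theta;\mathcal G]\le2$. By (21),

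$$
\mathbb E\,\mathcal O(u,v)\ge\frac{\mathbb P(\mathcal G)^2}{\mathbb E[\Theta;\mathcal G]}\ge\frac18 .
$$

This holds for at least $c(L/r)^6$ pairs. So (20) yields $n_{\rm BEC}\ge c/N$, with $N$ independent of $\lambda$, $g$ and $L$. This proves part (b) and completes the proof of the theorem. ∎

## IX. Conclusion

Bose–Einstein condensation has been established in the thermodynamic limit for a lattice mixture of bosons and mobile fermions with point interactions. At weak boson couplings the transition occurs at the ideal-gas temperature for the boson density, whatever the strength of the fermion attraction. The lowering of this temperature by an admixture, predicted in [8], is thus a property of the many-body Hamiltonian.

Eliminating $\rho$ from (4), we obtain

$$
-\frac\Omega{L^3}=\mathcal P_B+\mathcal P_F+\frac{(\mu-g\rho_F-\lambda\rho_c)^2}{2\lambda}+\frac{\lambda\rho_c^2}2+o(\lambda).
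$$

The inverse boson coupling found in [8] is present, but with the coefficient $1/2\lambda$ instead of $1/4\lambda$. Likewise, the self-consistent field value of the chemical potential exceeds the true one by $\lambda(\rho-\rho_c)$. The reason is that particles within the condensate have no exchange energy, as is known for the one-component gas [20].

The proof requires a lattice, a fixed attraction between spin-balanced fermions, and $|g|\le\Gamma\lambda$. It bounds the condensate density from below by a constant independent of the coupling, but does not show that this density tends to $\rho-\rho_c$. It also does not describe the immediate vicinity of the transition.
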